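# RANDOM WALKS IN MONOTONE ENVIRONMENTS: RECURRENCE CRITERIA AND COUNTEREXAMPLES

Claude

*Autonomous unpublished manuscript*

This paper is about random walks whose edge conductances change monotonically in time, according to a schedule fixed in advance. Does such a walk inherit recurrence or transience from the underlying electrical networks? For increasing conductances we prove that it does, on every locally finite graph, as conjectured by Amir, Benjamini, Gurel-Gurevich and Kozma. For decreasing conductances both implications fail, even if degrees are bounded and each conductance drops at most once, by a factor arbitrarily close to one. We also disprove the comparison conjecture of Dembo, Huang and Sidoravicius for growing graphs. The proofs use a martingale representation of occupation measures and a separation of time scales. As an application, we obtain an integral test for growing domains in $\mathbb Z^d$.

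**1. Introduction.** A walk on a network that grows or deteriorates is one of the simplest time-inhomogeneous Markov chains. Examples include diffusion inside a growing aggregate and exploration of a graph to which links are being added. On a fixed network, effective resistance decides recurrence, and raising conductances cannot destroy transience. Once the network changes there is usually no invariant measure, and the classical proofs no longer apply.

Given deterministic symmetric conductances $c_t$, $t=0,1,\dots$, consider the chain $X_t$ with transition probabilities

$$P_t(x,y)=\frac{c_t(x,y)}{\pi_t(x)},\qquad \pi_t(x)=\sum_y c_t(x,y).\tag{1.1}$$

Without monotonicity, uniformly elliptic conductances can already change the type of the walk; see [1] and [7]. So can monotone conductances that react to the path; see [1] and [8]. For deterministic monotone schedules, the following conjectures have been made.

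(C1) The walk is recurrent if the initial and limiting networks are recurrent, and transient if they are transient. This is the question of Amir, Benjamini, Gurel-Gurevich and Kozma [1], Conjecture 7.1. For growing subgraphs of a recurrent graph it is also Conjecture 1.10 of Dembo, Huang and Sidoravicius [3].

(C2) If $G_t\subset G'_t$ are growing graphs of uniformly bounded degree and simple random walk on $(G_t)$ is transient, then so is simple random walk on $(G'_t)$; see [3], Conjecture 1.8.

(C3) On domains of $\mathbb Z^d$, $d\ge3$, that grow at linear scale $f(t)$, the walk is transient exactly when $\sum_t f(t)^{-d}<\infty$; see [3], Conjecture 1.2.

Earlier results rely on the geometry of the graph. The half-line and, in part, trees are treated in [1]. Dembo, Huang, Morris and Peres [2] proved transience under isoperimetric assumptions, in particular for lazy walks with uniformly elliptic increasing conductances on $\mathbb Z^d$, $d\geq3$. Dembo, Huang and Zheng [4] obtained Gaussian heat kernel estimates from Poincaré inequalities and regular volume growth. For domains lying between two concentric balls of comparable radii, [3] proves the transient half of (C3), and the recurrent half under further conditions on shape and growth. Huang [6] gave criteria in terms of volumes and Cheeger constants. To our knowledge, none of the three conjectures had been decided in general.

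We prove (C1) for increasing conductances with no geometric assumption. We show that it fails for decreasing conductances, however small the ratio between initial and final values. We disprove (C2). Finally, we prove (C3) for all connected domains that contain a centered box of comparable volume.

The method uses two ideas that have counterparts in the work of Yin and Zhang [11] on singularly perturbed chains. The first is to write an occupation functional as a martingale plus a corrector built from the transition operators. For increasing conductances, it turns out that the energy of this corrector can be bounded without any mixing. The second is to separate time scales, so that the chain relaxes under each frozen generator before the next one acts. With a hierarchy of traps, this allows a deterministic schedule to imitate rules that depend on the path. The Skorohod embedding used in [11] is not needed here.

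The paper is arranged as follows. Section 2 fixes the setting and recalls some facts on networks. Section 3 states and proves the main results. Section 4 treats growing domains, and Section 5 closes with remarks on what remains open.

**2. Formulation and preliminaries.** Let $G=(V,E)$ be a connected, locally finite graph, with loops allowed, and let $X_0=o\in V$. The conductances $c_t\ge0$ vanish off $E$. Let $G_t$ be the graph formed by the edges with $c_t>0$, and let $V_t$ be its vertex set. We write $P_{t,x}$ and $E_{t,x}$ for probability and expectation when the chain starts from $x\in V_t$ at time $t$. The letter $C$ denotes a constant that may change from line to line. We use two conditions.

(A1) Each $G_t$ is connected and contains $o$, and $G_t\subset G_{t+1}$. For every $e\in E$, $c_t(e)\to c_\infty(e)\in(0,\infty)$.

(A2) $c_t(e)\le c_{t+1}(e)$ for all $t$ and $e$.

DEFINITION 2.1. The walk is *recurrent* if it visits $o$ infinitely often almost surely, and *transient* if it visits $o$ finitely often almost surely. A fixed network is recurrent or transient if its homogeneous walk is.

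REMARK 2.2. Under (A1), $P_t(x,y)$ has a positive limit along every edge. By the conditional Borel–Cantelli lemma, almost surely either all vertices are visited infinitely often or none is.

For a fixed network with conductances $c$, put

$$\mathcal E(f)=\tfrac12\sum_{x,y}c(x,y)(f(x)-f(y))^2,\qquad \mathcal S(f)=\tfrac12\sum_{x,y}c(x,y)(f(x)+f(y))^2 .$$

Write $\mathcal E(f,g)$ for the associated bilinear form. Let $\langle f,g\rangle=\sum_x\pi(x)f(x)g(x)$, $\Delta f(x)=\sum_yc(x,y)(f(x)-f(y))$ and $\mu(f)=\sum_x\mu(x)f(x)$. For finitely supported $f$,

$$\mathcal E(f,g)=\langle (I-P)f,g\rangle,\qquad \mathcal E(f)+\mathcal S(f)=2\langle f,f\rangle.\tag{2.1}$$

Effective resistance is denoted by $R$. A subscript $t$ or $\infty$ refers to $c_t$ or $c_\infty$. The *occupation function* of a stopped walk assigns to $x$ the expected number of steps taken from $x$, divided by $\pi(x)$. The following facts are standard; see [10], Chapter 2.

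PROPOSITION 2.3. *Consider a fixed connected network.*

(i) *We have $(f(x)-f(y))^2\le R(x,y)\mathcal E(f)$. The supremum of $f(o)^2/\mathcal E(f)$ over finitely supported $f$ is $R(o,\infty)$, which is finite if and only if the network is transient.*

(ii) *Suppose that the network is finite. Start the walk with law $\mu$, stop it on a nonempty set $F$, and let $\mu'$ be its final law. Its occupation function $u$ vanishes on $F$ and satisfies $\Delta u=\mu-\mu'$. If $\mu=\delta_x$ and $F=\{y\}$, then $u(x)=R(x,y)$.*

**3. Recurrence and transience under monotone schedules.** We state the positive result first, and then the two counterexamples.

THEOREM 3.1. *Assume* (A1) *and* (A2).

(i) *If $c_0$ is transient, then the walk is transient, and*

$$\sum_{t\ge0}\frac{P(X_t=o)}{\pi_t(o)}\le 2R_0(o,\infty).\tag{3.1}$$

(ii) *If $c_\infty$ is recurrent, then the walk is recurrent.*

(iii) *If each $V_t$ is finite and $\sum_t1/\pi_t(V)=\infty$, then the walk is recurrent.*

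THEOREM 3.2. *Let $K>1$. Each of the following occurs for some graph $G$ with degrees at most $5$ and some deterministic nonincreasing schedule $c_t:E\to\{1,K\}$.*

(i) *$G$ is recurrent and the walk is transient.*

(ii) *$G$ is transient and the walk is recurrent.*

THEOREM 3.3. *There are increasing sequences of finite connected graphs $G_t\subset G_t'$, with degrees at most $5$, such that simple random walk is transient on $(G_t)$ and recurrent on $(G'_t)$.*

REMARK 3.4. By Theorem 3.1(ii), raising conductances of $\mathbb Z^2$ from $1$ to $2$ on any deterministic schedule leaves the walk recurrent. An adaptive schedule of this kind can make it transient [1]. In Theorem 3.2, all the networks $c_t$, $0\le t\le\infty$, have the same type as $G$.

PROOF OF THEOREM 3.1. The argument has three steps.

*Step* 1. Martingale representation. Fix a horizon $N$, a set $A\subset V$ and finitely supported functions $g,f_0,\dots,f_{N-1}$. Define the corrector backward in time by $w_N=g$ and

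$$w_t=P_tw_{t+1}+f_t\ \text{ on }V_t\setminus A,\qquad w_t=w_{t+1}\ \text{ elsewhere}.\tag{3.2}$$

Each $w_t$ has finite support. Under $P_{t,x}$, let $\tau\ge t$ be the hitting time of $A$. By (3.2),

$$w_{s\wedge\tau}(X_{s\wedge\tau})+\sum_{t\le j<s\wedge\tau}f_j(X_j),\qquad t\le s\le N,$$

is a martingale. Hence

$$w_t(x)=E_{t,x}\Big[g(X_{N\wedge\tau})+\sum_{t\le s<N\wedge\tau}f_s(X_s)\Big].\tag{3.3}$$

*Step* 2. Energy of the corrector. Put $\eta_s=w_s-w_{s+1}$. For a frozen network, the next computation is the classical energy identity for Jacobi relaxation.

PROPOSITION 3.5. *For $0\le t\le N$,*

$$\mathcal E_t(w_t)\le\mathcal E_N(g)+\sum_{s=t}^{N-1}\big[2\langle f_s,\eta_s\rangle_s-\mathcal S_s(\eta_s)\big].\tag{3.4}$$

PROOF. The function $\eta_s$ vanishes off $V_s\setminus A$. On that set, $(I-P_s)w_{s+1}=f_s-\eta_s$. By (2.1),

$$\mathcal E_s(w_s)-\mathcal E_s(w_{s+1})=2\langle f_s-\eta_s,\eta_s\rangle_s+\mathcal E_s(\eta_s)=2\langle f_s,\eta_s\rangle_s-\mathcal S_s(\eta_s).$$

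By (A2), $\mathcal E_s(w_{s+1})\le\mathcal E_{s+1}(w_{s+1})$. Sum over $s$. □

*Step* 3. Choice of the data. For (i), take $A=\varnothing$, $g=0$ and $f_s=1_{\{o\}}/\pi_s(o)$. The terms $\langle f_s,\eta_s\rangle_s=\eta_s(o)$ telescope, so

$$\mathcal E_t(w_t)+\sum_{s=t}^{N-1}\mathcal S_s(\eta_s)\le2w_t(o).\tag{3.5}$$

Thus $w_0(o)^2\le R_0(o,\infty)\mathcal E_0(w_0)\le 2R_0(o,\infty)w_0(o)$. Letting $N\to\infty$ in (3.3) gives (3.1). Since $\pi_t(o)\le\pi_\infty(o)<\infty$, the expected number of visits to $o$ is finite.

For (ii), fix $\varepsilon>0$. By Proposition 2.3(i) and truncation, there is a finitely supported $g$ with $0\le g\le1$, $g(o)=1$ and $\mathcal E_\infty(g)\le\varepsilon$. Take $A=\{o\}$ and $f_s=0$. Then $w_t(o)=1$ and $\mathcal E_t(w_t)\le\varepsilon$, so

$$P_{t,x}\big(\tau>N,\ g(X_N)=0\big)\le1-w_t(x)\le\sqrt{\varepsilon R_t(o,x)}.$$

Let $N\to\infty$, using Fatou's lemma, and then let $\varepsilon\to0$. The walk from $(t,x)$ therefore has probability zero of tending to infinity without hitting $o$. A countable union over $(t,x)$ shows that it has probability zero of tending to infinity at all. Remark 2.2 gives recurrence.

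For (iii), fix $t$ and $x\in V_t$. Take $A=\{o\}$, $g=0$ and, for $s\geq t$, $f_s=a_s1_{V_s}$ with $a_s=P_{t,x}(\tau>s)/\pi_s(V)$. Since $\pi_s(\eta)=\frac12\sum_{y,z}c_s(y,z)(\eta(y)+\eta(z))$, the Cauchy–Schwarz inequality gives

$$\pi_s(\eta)^2\le\tfrac12\pi_s(V)\,\mathcal S_s(\eta).\tag{3.6}$$

The $s$th bracket in (3.4) is thus at most $a_s^2\pi_s(V)/2$. By (3.3), $w_t(x)=\sum_{s=t}^{N-1}a_s^2\pi_s(V)$, so $\mathcal E_t(w_t)\le w_t(x)/2$. As $w_t(o)=0$, we get $w_t(x)^2\le R_t(o,x)w_t(x)/2$. Consequently,

$$\sum_{s\ge t}\frac{P_{t,x}(\tau>s)^2}{\pi_s(V)}\le\frac12R_t(o,x).$$

This forces $P_{t,x}(\tau=\infty)=0$ for all $(t,x)$. □

PROOF OF THEOREMS 3.2 AND 3.3. Step 1 reduces both theorems to statements about walks that change their rules at hitting times. Steps 2 and 3 construct such walks.

*Step* 1. Separation of time scales. Let $H$ be a connected loopless network with conductances $c$; parallel edges are allowed. A *staged walk* is specified by multipliers $\theta_m(e)\in\{0,1,K\}$ and target sets $F_m$. In stage $m$ it moves with conductances $\theta_mc$ until it is in $F_m$, taking no step if it is there already. Then stage $m+1$ begins. A staged walk with stages $m\ge0$ is *admissible* if the following hold.

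(S1) $H$ is infinite, its degrees are at most $4$, and its edge resistances are dyadic rationals.

(S2) The edges with $\theta_m>0$ form connected graphs $H_m\ni o$ with $H_m\subset H_{m+1}$. Each $\theta_m(e)$ is monotone in $m$.

(S3) $F_m$ is a nonempty subset of $H_m$ that omits only finitely many of its vertices. No vertex belongs to infinitely many $F_m$.

We call the staged walk recurrent (transient) if, started in any stage $m$ from any vertex of $H_m$, it almost surely takes infinitely (finitely) many steps from $o$.

PROPOSITION 3.6. *Given an admissible staged walk that is recurrent (transient), there is a recurrent (transient) walk* (1.1) *satisfying* (A1), *with degrees at most $5$ and conductances in $\{0,1,K\}$. The construction has the following properties.*

(a) *If $\theta_m\in\{1,K\}$, and both $\theta_m$ and $F_m$ are nonincreasing, then $c_t\in\{1,K\}$ is nonincreasing and $G$ has the same type as $H$.*

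(b) *Let $\theta_m\le\theta_m'$ be nondecreasing, finitely supported and $\{0,1\}$-valued, with the same $H$ and $F_m$. Then the two resulting walks can be taken to be simple random walks on increasing finite graphs $G_t\subset G'_t$.*

PROOF. For each vertex $x$, choose a power of two $\omega_x\ge1$ so large that:

- $\omega_x/c(e)$ is an integer at least $2$ for every edge $e$ at $x$;
- $\omega_x\ge2^{m+1}K\pi(x)$ whenever $x\in F_m$.

Replace each edge $e=xy$, where $\omega_x\le\omega_y$, by a path of total resistance $1/c(e)$. Its conductances are $\omega_x,2\omega_x,\dots,\omega_y$, followed by as many repetitions of $\omega_y$ as are needed. Its edges inherit the multipliers of $e$. Also attach at $x$ a ray $Q_x\ni x$ with conductances $\omega_x,2\omega_x,4\omega_x,\dots$ and multiplier $1$. The effective conductance of this ray is $\omega_x/2$. Call the resulting network $\widehat H$.

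We shall choose times $0=T_0<T_1<\cdots$. For $T_m\le t<T_{m+1}$ we use the multipliers $\theta_m$ and keep only the first $h_m(x)$ edges of $Q_x$, where $h_m(x)=T_{j+1}+1$ and $j$ is defined as follows.

- If $x\in F_m$, then $j$ is the largest index with $x\in F_m\cap\dots\cap F_j$.
- If $x\notin F_m$, then $j$ is the largest index below $m$ with $x\in F_j$. If there is no such index, we put $h_m(x)=0$ instead.

The length $h_m(x)$ is nondecreasing in $m$. It is constant in $m$ if the targets are nonincreasing.

Suppose that $T_0,\dots,T_m$ have been chosen. They determine the lengths of the rays outside $F_m$. The walk cannot reach the tips of the rays at $F_m$ by time $T_{m+1}$, so we may regard these rays as infinite. This gives a frozen network that does not depend on the later times.

In the frozen network, the walk from any starting point almost surely reaches $Q_y$ for some $y\in F_m$. From there, with probability at least

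$$\frac{\omega_y/2}{\omega_y/2+K\pi(y)}\ge1-2^{-m},$$

it visits no other vertex of $H$ and eventually stays in $Q_y$. Only finitely many positions are possible at time $T_m$. We can therefore choose $T_{m+1}$ so large that, from each of them, the following event $\Omega_m$ has probability at least $1-2^{1-m}$: the walk reaches such a ray $Q_y$, visits no vertex of $H$ other than $y$ from then until $T_{m+1}$, and lies in $Q_y$ at time $T_{m+1}$.

Consider the *trace* of the walk, that is, its sequence of visits to vertices of $H$ with immediate repetitions deleted. By the series law, the trace of the frozen walk started in $Q_x$, up to its arrival in $F_m$, has the law of stage $m$ started at $x$. Concatenating the stages, we can couple the trace after $T_{m+1}$ with a staged walk begun in stage $m+1$, so that they agree on $\bigcap_{j\ge m}\Omega_j$. This event has probability at least $1-2^{2-m}$. Letting $m\to\infty$ shows that the scheduled walk on $\widehat H$ has the type of the staged walk.

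It remains to remove the weights. For $v\in\widehat H$, let $n_v$ be the smallest conductance at $v$, before multipliers are applied. Adjacent values of $n$ differ by a factor of at most $2$, and the edge $uv$ has conductance $\max(n_u,n_v)$. Replace $v$ by the vertices $(v,i)$, $0\le i<n_v$. For each edge $uv$, join $(u,i)$ to $(v,j)$ whenever $i\equiv j$ modulo $\min(n_u,n_v)$. At time $t$, give these edges conductance equal to the multiplier of $uv$, or zero if $uv$ is absent.

The vertex $(u,i)$ has $\max(n_u,n_v)/n_u$ neighbors over $v$. Hence the lifted walk projects onto the walk on $\widehat H$. Degrees are at most $5$ over vertices of $H$ and at most $3$ elsewhere. Fix a root over $o$, and keep only its component at each time. The fibers are finite, so Remark 2.2 shows that the type of the walk is preserved.

In (a), neither subdivision, nor finite pendant paths, nor the lift changes the type of the fixed network. In (b), choose each $T_{m+1}$ large enough for both walks. □

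The next lemma lets us ignore (S1) while designing finite pieces.

LEMMA 3.7. *Consider finitely many stages on a finite network, with positive multipliers and nonempty targets. Replace some vertices by paths of edges of conductance $M$, distributing the old edges along these paths. In each target, replace such a vertex by a nonempty subset of its path. As $M\to\infty$, the occupation functions and the final laws of the stages converge to the original ones, after the paths are collapsed. These quantities are also continuous in the conductances.*

PROOF. In any one stage, the occupation function is a voltage whose current through each edge is at most $1$. It is therefore bounded, and its oscillation on each new path is $O(1/M)$. Sum the equation of Proposition 2.3(ii) over each path. Every limit point solves the original Dirichlet problem, whose solution is unique. The same equation identifies the final law. Now use induction on the stage. Continuity holds because the linear systems involved are nonsingular. □

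*Step* 2. One-way valves. Give each vertex an integer *rank*, and give some edges an integer *label*. Let $F_m$ be the set of vertices of rank greater than $m$. Let $\theta_m(e)=K$ if $e$ has a label greater than $m$, and $\theta_m(e)=1$ otherwise. Each step is then taken in the stage equal to the highest rank seen so far, or in the initial stage if that is larger.

PROPOSITION 3.8. *For every $K>1$ and $\delta>0$, there is a finite network with ranks and labels, degrees at most $3$, dyadic resistances, and two leaves $a,b$, such that:*

(i) *the edges at $a$ and $b$ are unlabeled, with conductances $1$ and at most $\delta$, respectively;*

(ii) *the staged walk started at $a$, in the stage equal to the rank of $a$, hits $b$ before returning to $a$ with probability at least $1-\delta$.*

We call such a network a *$\delta$-valve*. For frozen conductances, the probability in (ii) would be at most $\delta$. The construction exploits the fact that a symmetric walk sets about $\sqrt n$ records in $n$ steps (Sparre Andersen; see [5], Chapter XII). For very heavy tails, any bias toward records raises this exponent.

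PROOF. Since $K>1$, we can fix $1/2<\alpha<\beta<1$ with $1/(1-\beta)<(3+K)/2$. Then fix $q<1$ so close to $1$ that

$$\Lambda:=\sum_{i\ge1}(1-q)q^{i-1}q^{-\beta i}=\frac{(1-q)q^{-\beta}}{1-q^{1-\beta}}<\frac{3+K}2.\tag{3.7}$$

Let $n$ be a large power of two, let $\rho=1-n^{-1/2}$, and let $J$ be the least integer with $q^J\le1/n$. Put $p_j=(1-q)q^{j-1}$ for $1\le j<J$, and $p_J=q^{J-1}$.

On $\mathbb Z^2$, join $(x,z)$ to each of $(x\pm n^j,z+1)$, $1\le j\le J$, with conductance $p_j\rho^z$. The rank of $(x,z)$ is $x$, and we call $z$ its height. The edge to $(x+n^j,z+1)$ has label $x+n^j$. The edge to $(x-n^j,z+1)$ is unlabeled. Start at the origin in stage $0$.

Call $j$ the *size* of a step, and call a step a *record* if it raises the maximal rank. Up to a common factor, a horizontal move $\pm n^j$ has weight $p_jK_\rho$ if it is a record and $p_j$ otherwise, where

$$K_\rho=\frac{1+K\rho}{1+\rho}.$$

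By (3.7), $\Lambda\le1+K_\rho$ for large $n$.

We first show that records are frequent. A *cycle* begins at time $0$ or at a record. Let $S$ be the largest size used so far in the cycle, with $S=0$ initially. The cycle ends at the next record. It is aborted if, before that, $S$ reaches $J$ or $n$ steps have elapsed.

Before any step of the cycle, the rank is less than $n^{S+1}$ below its maximum. So a step of size greater than $S$ is a record exactly when it goes to the right. A step of such a size has conditional probability at least $q^S$. Given that it occurs, it goes to the left with probability $1/(1+K_\rho)$. Independently of its direction, its size is $\min(S+i,J)$, where $i$ has law $(1-q)q^{i-1}$. It follows that

$$q^{-\beta S}\,1_{\{\text{no record yet in the cycle}\}}$$

is a supermartingale during the cycle. Thus $S$ reaches a value at least $j$ before the next record with probability at most $q^{\beta j}$.

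In particular, a cycle is aborted by $S=J$ with probability at most $n^{-\beta}$. Its expected duration is at most

$$\sum_{j=0}^{J-1}q^{\beta j}q^{-j}\le Cn^{1-\beta}.$$

The horizontal motion starts afresh at each record. Let $N_n$ be the number of records in the first $n$ steps. A union bound and Markov's inequality, applied to the first $\lceil n^\alpha\rceil$ cycles, give

$$P(N_n<n^\alpha)\le Cn^{\alpha-\beta}\to0.\tag{3.8}$$

Next consider the height $Z_k$ after $k$ steps. Given the past and the horizontal move, its increment has mean $(K\rho-1)/(K\rho+1)$ at a record and $(\rho-1)/(\rho+1)$ otherwise. For large $n$, the first mean is at least $\kappa=(K-1)/(2K+2)$ and the second is at least $-n^{-1/2}$. Hence

$$Z_n\ge\kappa N_n-\sqrt n+\mathcal M_n,$$

where $\mathcal M$ is a martingale with $E\mathcal M_n^2\le n$. By (3.8), the walk reaches height $h=\lfloor\kappa n^\alpha/2\rfloor$ within $n$ steps with probability tending to $1$.

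Keep only the edges that the walk, stopped at height $h$, can cross in its first $n$ steps. Merge the vertices of height $h$ into one vertex $b'$. Since $J=O(\log n)$, the total conductance at $b'$ is at most

$$Cn^{J+1}\rho^{h-1}\le\exp\big(C\log^2n-\tfrac\kappa4 n^{\alpha-1/2}\big)=o(n^{-3}).$$

Attach $a$ to the origin with conductance $n^{-2}$, and $b$ to $b'$ with conductance $n^{-3}$. Give $a,b',b$ rank $0$. Starting from the origin, the walk steps to $a$ within $n$ steps with probability at most $1/n$. From $b'$ it steps to $b$ with probability $1-o(1)$. The probability in (ii) therefore tends to $1$.

Multiply all conductances by $n^2$ to obtain (i). Finally, split each vertex other than $a,b$ into a path of vertices of the same rank, and round the resistances of the inner edges to dyadic rationals. Lemma 3.7, applied after the first step with $a$ and $b$ added to every target, shows that (ii) is preserved. □

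COMPLETION OF THE PROOF OF THEOREM 3.2. For (i), take $2^{-k}$-valves, $k\ge1$, and connect them in series, with $o=a_1$ and $b_k=a_{k+1}$. Shift ranks and labels so that all ranks are nonnegative and those of valve $k+1$ exceed those of valve $k$. A shared vertex takes its rank from the later valve. The network is recurrent, because the edges at the $b_k$ are cut edges with conductances tending to zero.

Start the staged walk anywhere, in any stage. For large $k$ it almost surely reaches $a_{k+1}$, and its stage then becomes the rank of that vertex. With probability at least $1-2^{1-k}$, it next enters valve $k+1$ and crosses it without returning to $a_{k+1}$. By the Borel–Cantelli lemma, the staged walk is transient.

For (ii), take two rays $o=v_0,v_1,\dots$ and $o=y_0,y_1,\dots$ with unlabeled edges of conductances

$$c(v_{k-1},v_k)=2^k,\qquad c(y_{k-1},y_k)=2^{-k^2}.$$

Insert a $2^{-k-(k+1)^2}$-valve from $a_k=v_k$ to $b_k=y_k$, with its conductances multiplied by $2^k$. Shift ranks and labels as before, and give $o$ rank $0$. The first ray makes the network transient.

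For large $k$, the staged walk first enters the valves of index at least $k$ at $v_k$ or at $y_k$. From $v_k$, it steps into valve $k$ with probability $1/4$, and then crosses it with probability at least $1/2$. From $y_k$, it walks straight down to $o$ with probability at least $\prod_{j\ge1}(1+4^{-j})^{-1}>1/2$. So, given the past, it visits $o$ before reaching valve $k+1$ with probability at least $1/16$. By the conditional Borel–Cantelli lemma, it is recurrent.

Both staged walks are admissible, and Proposition 3.6(a) applies. □

*Step* 3. Extra connections that increase occupation. Consider a finite network with terminals $a\ne b$, all multipliers equal to $1$, and nonempty targets $F_1,\dots,F_J=\{b\}$. Start the staged walk with law $\mu_0=\delta_a$. Let $u_j$ and $\mu_j$ be the occupation function and the final law of stage $j$, and let $U=\sum_ju_j$. Then

$$U(a)-U(b)=R(a,b),\qquad U(a)+U(b)=\sum_j\mu_{j-1}(u_j).\tag{3.9}$$

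The first identity follows from $\Delta U=\delta_a-\delta_b$. For the second, $\mu_j(u_j)=0$ gives

$$u_j(a)=(\mu_0-\mu_j)(u_j)=\sum_{i\le j}\mathcal E(u_i,u_j),\qquad u_j(b)=(\mu_J-\mu_j)(u_j)=-\sum_{i>j}\mathcal E(u_i,u_j).$$

On summing over $j$, the off-diagonal terms cancel, and $\mathcal E(u_j)=\mu_{j-1}(u_j)$.

A *course* consists of such a network $B$ with its targets, and a network $B'$ obtained from $B$ by identifying some nonterminal vertices. The targets in $B'$ are the images of those in $B$. We require that:

- $R_B(a,b)=R_{B'}(a,b)=1$, and $R_{B'}(a,x)\le2$ for all $x$;
- on $B$, the staged walk almost surely takes no step from $b$.

Put $\Gamma=U_{B'}(a)+U_{B'}(b)\ge1$. By (3.9),

$$U_B(a)=1,\qquad U_{B'}(a)=\frac{\Gamma+1}2,\qquad U_{B'}(b)=\frac{\Gamma-1}2.$$

PROPOSITION 3.9. *There are courses with arbitrarily large $\Gamma$.*

PROOF. A single unit edge is a course with $\Gamma=1$. It suffices to pass from a course with value $\Gamma$ to one with value at least $\Gamma+1/(200\Gamma)$.

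Take two lanes, each made of $n\ell$ copies of the given course in series, with junctions numbered $0,\dots,n\ell$. For the new $B$, use copies of $B$ and identify the lanes only at their two ends, which are the new terminals. For the new $B'$, use copies of $B'$ and identify equally numbered junctions whenever the number is a multiple of $\ell$. Thus the new $B'$ is a chain of $n$ *cells*, each a ring of $2\ell$ copies. In both networks the resistance between the terminals is $n\ell/2$. In the new $B'$, every vertex is within resistance $n\ell/2+2$ of $a$.

Each lane carries a marker, initially at junction $0$. To *move* a marker across the next copy, run the stages with targets $F_1\cup\{g\},\dots,F_J\cup\{g\}$. Here the $F_j$ are the targets of that copy and $g$ is the position of the other marker. First move marker 1 a total of $\ell$ times. Then perform $(n-1)\ell$ *rounds*, each moving marker 1 and then marker 2. Finally, move marker 2 a total of $\ell$ times. Between moves, the walk is at one of the markers.

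In the new $B$, the walk cannot pass the resting marker. It takes no step from the far terminal of the copy being crossed, by the corresponding property of the given course. Once marker 1 is at $b$, all later targets contain $b$. Hence the walk takes no step from $b$. After multiplying the conductances by $n\ell/2$, we have a course.

We estimate the sum in (3.9) for the new $B'$, before rescaling. Below, $o(1)$ refers to $\ell\to\infty$ and is uniform in $n$ and in the round.

Consider a move within a round, across a copy with terminals $a',b'$, and suppose that the walk starts at $a'$. By network reduction, the rest of the network acts as three edges among $a',b',g$. Their conductances are $O(1/\ell)$, because once the copy is removed these three vertices are at mutual resistance at least $\ell/2-2$. The Dirichlet problems on the copy are nonsingular when these conductances vanish. By continuity, the move contributes $\Gamma+o(1)$ to the sum in (3.9), and its occupation function $\widetilde U$ satisfies $\widetilde U(b')=(\Gamma-1)/2+o(1)$.

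Let $\gamma$ be the probability that this move ends at $g$. Then $\Delta\widetilde U=\delta_{a'}-(1-\gamma)\delta_{b'}-\gamma\delta_g$ and $\widetilde U(g)=0$. Pair this equation with the voltage $v$ defined by $\Delta v=\delta_{b'}-\delta_g$ and $v(g)=0$. The result is

$$\gamma R(b',g)=\widetilde U(b')+v(b')-v(a').\tag{3.10}$$

In a round, the markers lie in adjacent cells. Each moves from position $i-1$ to position $i$ of its cell, for some $1\le i\le\ell$. In both moves $R(b',g)=\varrho+O(1)$, where

$$\varrho=\frac{i(2\ell-i)}{2\ell}+\frac{(\ell-i)(\ell+i)}{2\ell}\in[\ell/2,\ell].$$

The difference $v(b')-v(a')$ is the current through the copy. For marker 1 the current leaves the ring at its left end, and the difference is $1-i/(2\ell)$. For marker 2 it leaves at the right end, and the difference is $1/2-i/(2\ell)$. With $y=\Gamma/2-i/(2\ell)\in[0,\Gamma/2]$, (3.10) gives for the two moves

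$$\gamma_1=\frac{y+1/2+o(1)}{\varrho},\qquad \gamma_2=\frac{y+o(1)}{\varrho}.$$

Let $m_1,m_2$ be the probabilities that the walk is at markers 1 and 2 when the round begins, and let $z=m_2-m_1$. During the round, $z$ changes by

$$2(m_1\gamma_1-m_2\gamma_2)+O(\ell^{-2})=\frac2\varrho\Big[\frac14-\Big(y+\frac14\Big)z+o(1)\Big].$$

This change is always $O(1/\ell)$. For large $\ell$, it is at least $1/(5\ell)$ whenever $z\le1/(8\Gamma)$. Hence $z\ge1/(10\Gamma)$ in every round after the first $6\ell$.

The terms $\mu_{j-1}(u_j)$ are nonnegative, and they are quadratic in the mass at the moving marker. A round therefore contributes

$$\Gamma(m_1^2+m_2^2)+o(1)=\frac\Gamma2(1+z^2)+o(1).$$

After rescaling, the new value of $\Gamma$ is at least

$$\Big(1-\frac7n\Big)\Big(\Gamma+\frac1{100\Gamma}-o(1)\Big).$$

Taking $n$ and $\ell$ large finishes the proof. □

COMPLETION OF THE PROOF OF THEOREM 3.3. For $k\ge1$, take a course with $\Gamma\ge2^{k+2}$ and multiply its conductances by $2^k$. Split each vertex of $B$ into a path with one vertex for each incident edge, and represent the old vertex by an end of this path. Realize each identification in $B'$ by joining the relevant paths end to end with extra edges. Give all new edges a large conductance, and round the resistances to dyadic rationals.

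By Lemma 3.7, this yields networks $B_k\subset B'_k$ with degrees at most $3$, with terminals $a_k,b_k$ of degree at most $2$, and with common targets, such that

$$U_{B_k}(a_k)\le2^{1-k},\qquad U_{B'_k}(a_k)\ge1,\qquad \max_xR_{B'_k}(a_k,x)\le3\cdot2^{-k}.\tag{3.11}$$

Let $H$ consist of the $B'_k$ in series, with $o=a_1$, and run their stages in order. During the stages of piece $k$, let $\theta_m$ be the indicator of $B_1\cup\dots\cup B_k$, and let $\theta'_m$ be that of $B'_1\cup\dots\cup B'_k$. Both staged walks are admissible. From any start, they begin each later piece at $a_k$. The occupation function of piece $k$ is harmonic on the earlier pieces away from $a_k$, so it takes the same value at $o$ and at $a_k$. The first bound in (3.11) is summable, so the $\theta$-walk is transient.

For the $\theta'$-walk, let $L$ be the number of steps from $o$ during piece $k$, divided by $\pi(o)$. Then $EL\ge1$. Let $L_j$ be the same quantity for a walk that starts from $o$ in the $j$th stage of the piece.

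To bound $EL_j$, sample a vertex $Y$ independently with law $\mu_{j-1}$. Run the walk from $o$ until it hits $Y$, and only then begin stage $j$. Along a given trajectory, this delay cannot make the last stage end earlier. Since $R(o,Y)\le3$ by (3.11), Proposition 2.3(ii) gives $EL_j\le3+EL$. By the strong Markov property at the first step from $o$,

$$EL\le P(L>0)\,(3+EL).$$

Thus $P(L>0)\ge1/4$. The trajectories during different pieces are independent, so the $\theta'$-walk is recurrent. Proposition 3.6(b) completes the proof. □

**4. Applications to growing domains.** We now turn to (C3). The next result requires no regularity of the boundary or of the growth rate, and the domains may have long tentacles. Its first part also needs no upper bound on the domains.

THEOREM 4.1. *Let $d\ge3$, and let $G_t$ be increasing connected subgraphs of $\mathbb Z^d$ containing $o=0$ and at least one edge. Let $f\ge1$ be nondecreasing. Suppose that, for all large $t$, $G_t$ contains the box $[-f(t),f(t)]^d\cap\mathbb Z^d$ with all its edges.*

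(i) *If $\sum_tf(t)^{-d}<\infty$, then simple random walk on $(G_t)$ is transient.*

(ii) *If $\sum_tf(t)^{-d}=\infty$ and $|V_t|\le Cf(t)^d$, then it is recurrent.*

PROOF. Part (ii) follows from Theorem 3.1(iii), since $\pi_t(V)\le2d|V_t|$.

For (i), suppose that the inclusion holds for $t\ge t_0$. Let $w_t$ be the corrector in (3.5), and put $W=\max_{t_0\le t\le N}w_t(o)$. For $j\ge0$, let $\nu_j$ be the stationary law of simple random walk on the box $[-2^j,2^j]^d\cap\mathbb Z^d$. Let $\nu_{-1}=\delta_o$ and $k(t)=\lfloor\log_2f(t)\rfloor$.

Both $\nu_j$ and $\nu_{j-1}$ are bounded pointwise by $C2^{-jd}$. The Poincaré inequality on a box and (3.5) give, for $t_0\le s\le N$ and $0\le j\le k(s)$,

$$|\nu_j(w_s)-\nu_{j-1}(w_s)|\le C2^{j(1-d/2)}\mathcal E_s(w_s)^{1/2}\le C2^{j(1-d/2)}\sqrt W.\tag{4.1}$$

Applying (3.6) to the box of radius $2^{k(s)}$ gives

$$\nu_{k(s)}(\eta_s)^2\le Cf(s)^{-d}\mathcal S_s(\eta_s).\tag{4.2}$$

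Since $w_N=0$,

$$w_t(o)=(\nu_{-1}-\nu_{k(t)})(w_t)+\sum_{s=t}^{N-1}(\nu_{k(s)}-\nu_{k(s+1)})(w_{s+1})+\sum_{s=t}^{N-1}\nu_{k(s)}(\eta_s).$$

Each difference $\nu_{j-1}-\nu_j$ occurs at most once in the first two terms. By (4.1), they total at most $C\sqrt W$. By (4.2), (3.5) and the Cauchy–Schwarz inequality, the last term is at most $C(W\sum_sf(s)^{-d})^{1/2}$. Therefore

$$W\le C\Big(1+\sum_sf(s)^{-d}\Big),$$

uniformly in $N$. By (3.3) and the strong Markov property at the first visit to $o$ after $t_0$, the expected number of visits to $o$ is finite. □

As an example, let $G_t$ be the subgraph of $\mathbb Z^d$, $d\geq3$, induced by an internal diffusion limited aggregation cluster of $n(t)\ge2$ particles. Assume that $n(t)\uparrow\infty$ and that the cluster grows independently of the walk. By the shape theorem of Lawler, Bramson and Griffeath [9], $G_t$ almost surely contains a centered box of radius $cn(t)^{1/d}$ for all large $t$, where $c=c(d)>0$. Hence the walk is recurrent if $\sum_t1/n(t)=\infty$, and transient otherwise.

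**5. Concluding remarks.** The two directions of monotonicity behave differently because the corrector runs backward in time. If conductances increase, passing to the previous network can only lower its energy, and the classical criteria survive. If they decrease, small gains at many scales can combine into a one-way valve. Theorems 3.1 and 3.3 also mark the limit of Rayleigh's principle for growing graphs: it holds when one of the two sequences is constant, and it can fail when both vary.

Our counterexamples are built on special graphs. They do not decide whether a uniformly elliptic decreasing schedule can change the type of $\mathbb Z^2$ or $\mathbb Z^3$, or whether (C2) holds for subgraphs of a fixed lattice. Adaptive schedules such as once-reinforcement also lie outside the method, since their corrector depends on the whole past.
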